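\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label={\it(\roman*)}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hdeg}{\widehat{\deg}}
\newcommand{\hdiv}{\widehat{\operatorname{div}}}
\newcommand{\hM}{\widehat M}
\newcommand{\hN}{\widehat N}
\newcommand{\oD}{\overline D}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
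\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{art}[theorem]{}

\begin{document}

\title[The Minkowski problem for heights]{Divisorial lattices and the Minkowski problem for heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moriwaki attached a height to every nef and big polarization of a finitely generated field. We solve the inverse problem over a proper adelic base curve in the sense of Chen and Moriwaki, where polarizations are taken in a completion of the arithmetically nef cone. In particular, a height with product formula on a finitely generated field of transcendence degree $d\geq1$ over $\Q$ comes from a polarization if and only if at most $\exp(O(R^{d+1}))$ elements have height $\leq R$, and the polarization is then unique. On the way, we prove Siu's inequality, the differentiability of the arithmetic volume and the existence of Zariski decompositions over adelic curves. The main tool is the supermodularity of the volume.
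\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Most finiteness proofs in diophantine geometry use two properties of heights, the product formula and Northcott's theorem. On a number field, the product formula determines the height up to a scalar. On a field of positive transcendence degree, it leaves an infinite dimensional cone of possibilities, some of which come from Arakelov theory. This paper determines which ones do.

\subsection{Heights on finitely generated fields}
Let $F$ be finitely generated of transcendence degree $d$ over $\Q$, and let $\overline L$ be a nef hermitian line bundle on a projective arithmetic model of $F$. A point $x=(x_0:\dots:x_r)\in\PP^r(F)$ defines an arithmetic divisor $\oD_x$ on some model, with Green function $\log\max_i|x_i|$. Moriwaki \cite{Mo} defines the height of $x$ as the arithmetic intersection number $\overline L^d\cdot\oD_x$. It is an integral over absolute values of $F$ which satisfy a product formula, and it has the Northcott property if $\overline L$ is big.

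\subsection{Arakelov theory over adelic curves}
Chen and Moriwaki \cite{CM1} take such a measure space of absolute values as their starting point and call it a \emph{proper adelic curve}. For countable fields, the resulting heights are the structures of \emph{globally valued fields} \cite{BDHS}. For projective varieties over a proper adelic curve, one has arithmetic volumes \cite{CM1}, intersection numbers \cite{CM2}, a Hilbert--Samuel formula \cite{CM3} and Fujita approximation \cite{Liu}.

Cai and Gubler \cite{CG} extend the intersection numbers to the singular metrics of Yuan--Zhang \cite{YZ} and Burgos--Kramer \cite{BK}. For this purpose, they introduce abstract divisorial spaces and their completions.

Over number fields, the variational theory rests on Yuan's arithmetic Siu inequality \cite{Yu} and on Chen's theorem that the volume is differentiable \cite{Ch2}. Over adelic curves, S\'edillot \cite{Se} has proved a differentiability theorem for the $\chi$-volume. To our knowledge, the theorems of Yuan and Chen were not available in this generality.

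\subsection{The Minkowski problem}
Minkowski showed that a convex body can be recovered, up to translation, from its surface area measure, and he characterized the measures which occur. The analogue in algebraic geometry asks to write a curve class as a power of a nef divisor class. It was studied by Lehmann and Xiao \cite{LX}, and Dang and Favre \cite[Theorem C]{DF} solved it for $b$-divisors in characteristic zero.

In the arithmetic setting, a height on $F$ is a linear form $\ell$ on the metrized divisors of all models of $F$, and the equation is
\begin{equation}\label{eq:mink}
L^d=\ell.
\end{equation}
It prescribes at once the Monge--Amp\`ere measures of $L$ at all places and the heights of all prime divisors on all models. The underlying geometric divisor is also unknown.

Approximate solutions were found by Ben Yaacov and Hrushovski \cite{BH} for function fields and by Szachniewicz \cite{Sz} over $\Q$: the forms $\overline A^d$ with $\overline A$ ample are dense for pointwise convergence, see \cite[Theorem 8.2]{BDHS}. For a fixed line bundle over a global field, Zhang \cite{Zh} studies the Monge--Amp\`ere equation which $\ell$ induces at one place.

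\subsection{A running example}\label{subsec:example}
Let $F=\Q(t)$. A semipositive toric Green function for the divisor $[\infty]$ of $\PP^1_\Q$ is given by continuous concave functions $\vartheta_v$ on $[0,1]$, one for each place $v$ of $\Q$. We take almost all of them to be zero and put $\vartheta=\sum_v\vartheta_v$. The metrized divisor $\oD$ is arithmetically nef if and only if $\vartheta\geq0$, and $\oD^2=2\int_0^1\vartheta$, see \cite[Example 6.33]{CG}.

In the height defined by $\oD$, the valuations at $t=0$ and $t=\infty$ have weights $\alpha_0=\vartheta(0)$ and $\alpha_\infty=\vartheta(1)$. Over the place $v$, the function $-\log|t|$ has the same distribution $\mu_v$ as $\vartheta_v'$. The product formula for $t$ reads
\[
\alpha_\infty-\alpha_0=\sum_v\int_\R u\,\mu_v(du).
\]
Conversely, $\vartheta'_v$ is the decreasing function with distribution $\mu_v$, so these data determine $\vartheta$. The conditions $\alpha_0,\alpha_\infty\geq0$ give $\vartheta\geq0$ by concavity. This is Minkowski's reconstruction of the plane convex body under the graph of $\vartheta$. If all $\vartheta_v$ vanish, then the body is flat, and all powers of $t$ have height zero.

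\subsection{Goals}
We want to solve \eqref{eq:mink} exactly and uniquely, and to do so over an adelic base curve. We follow the variational method of the works above. It needs a space of polarizations in which minimizing sequences converge, and it needs a volume function which can be differentiated at the limit. The space is a completion as in \cite{CG}, with a big divisor in place of the boundary divisor and with pseudo-effectivity in place of effectivity.

\subsection{Divisorial lattices}
The metrized divisors on all models of $F$ form a vector lattice under the maximum and minimum of Green functions. An elementary exact sequence shows that the volume is \emph{supermodular}:
\[
\vol(x+|y|)+\vol(x-|y|)\geq\vol(x+y)+\vol(x-y).
\]
On the other hand, a root of the volume is concave. The two facts together imply that the directions in which the volume is differentiable form a vector \emph{lattice}. This lattice contains the principal divisors, along which the volume is constant, and this forces it to be the whole space. The argument uses neither Bergman kernels nor pluripotential theory, so it applies over an adelic curve. We carry it out for abstract structures which we call divisorial lattices.

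\subsection{Notation and terminology}\label{subsec:notation}
We fix a proper adelic curve $S=(K,\Omega,\mathcal A,\nu)$ with normalized archimedean absolute values. We assume that $K$ is countable and perfect, and that the height of $K$ is not identically zero. Let $F$ be the function field of a geometrically integral variety over $K$ of dimension $d\geq1$, and put $n=d+1$. A \emph{model} is a normal projective variety $X$ over $K$ with function field $F$. We use the following spaces and cones:
\begin{itemize}
\item $M$ is the direct limit over all models of the spaces $\widehat{\mathrm{Div}}_{S,\Q}(X)$ of $\Q$-Cartier divisors with an $S$-measurable, $S$-bounded Green function \cite[6.15]{CG}.
\item $N\subset M$ is the direct limit of the arithmetically nef cones $N'_{S,\Q}(X)$ of \cite[Proposition 6.36]{CG}. We fix an $S$-ample $b\in N$.
\item $x\leq y$ means that $y-x$ is pseudo-effective, that is, $\vol(y-x+\varepsilon b)>0$ for all $\varepsilon\in\Q_{>0}$.
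\item $\hM$ is the completion of $M$ for $\|x\|=\inf\{\varepsilon\in\Q_{>0}\mid-\varepsilon b\leq x\leq\varepsilon b\}$, and $\hN$ is the closure of $N$ in $\hM$, see \ref{completion}.
\item A \emph{polarization} is an element $L\in\hN$ with $L^n>0$.
\end{itemize}
The intersection numbers extend to $\hM\times\hN^d$. Every strongly arithmetically nef compactified divisor of \cite{CG} defines an element of $\hN$, see Remark \ref{rem:compactified}.

\subsection{Main results}
For a linear form $\ell\colon M\to\R$, we put
\[
m(\ell)=\inf\bigl\{\ell(A)/(A^n)^{1/n}\bigm|A\in N,\ A^n>0\bigr\}.
\]

\begin{theointro}\label{thmA}
Let $\ell\colon M\to\R$ be linear and non-negative on effective divisors. Then the following are equivalent:
\begin{enumerate}
\item There is a polarization $L$ with $\ell(x)=L^d\cdot x$ for all $x\in M$.
\item There is $\varepsilon>0$ with $\ell(A)\geq\varepsilon\,b^d\cdot A$ for all $A\in N$.
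\item We have $m(\ell)>0$.
\end{enumerate}
The polarization $L$ is unique and satisfies $L^n=m(\ell)^{n/d}$. It depends continuously on $\ell$ for uniform convergence on bounded subsets of $N$.
\end{theointro}

For example, let $(p_j)$ be a generic sequence of algebraic points such that $\ell(x)=\lim_jh_x(p_j)$ exists for all $x\in M$. Then $\ell+b^d$ satisfies {\it(ii)}, so $\ell=L^d-b^d$ for a unique polarization $L$.

Now let $F$ be finitely generated over $\Q$, let $K$ be the algebraic closure of $\Q$ in $F$, and let $S$ be the standard adelic curve of this number field. Then the solvability of \eqref{eq:mink} can be read off from Northcott's theorem.

\begin{theointro}\label{thmB}
Let $h$ be the height of any proper adelic curve with underlying field $F$. Then the following are equivalent:
\begin{enumerate}
\item There is a polarization $L$ with $h(x)=L^d\cdot\oD_x$ for all $r$ and all $x\in\PP^r(F)$.
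\item There is $\varepsilon>0$ with $h(x)\geq\varepsilon\,b^d\cdot\oD_x$ for all $x\in\PP^1(F)$.
\item We have $\log\#\{x\in\PP^1(F)\mid h(x)\leq R\}=O(R^{d+1})$ for $R\to\infty$.
\end{enumerate}
This gives a bijection between the polarizations and the heights satisfying {\it(iii)}.
\end{theointro}

Both results depend on the following theorem, in which $S$ is again as in \S\ref{subsec:notation}.

\begin{theointro}\label{thmC}
The volume extends to a continuous function on $\hM$ with the following properties:
\begin{enumerate}
\item For $A,B\in\hN$, we have $\vol(A-B)\geq A^n-nA^d\cdot B$.
\item If $\vol(x)>0$, then there is a unique $P\in\hN$ with $P\leq x$ and $P^n=\vol(x)$.
\item For such $x$ and $P$, we have $P^d\cdot(x-P)=0$, and for all $y\in\hM$
\[
\frac{d}{dt}\Big|_{t=0}\vol(x+ty)=nP^d\cdot y.
\]
\end{enumerate}
\end{theointro}

In Sections \ref{sec:lattices}--\ref{sec:mink}, we prove Theorems \ref{thmA} and \ref{thmC} for divisorial lattices. Section \ref{sec:global} verifies the axioms over an adelic curve, and Section \ref{sec:moriwaki} proves Theorem \ref{thmB}.

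Two questions are not treated. We do not study \eqref{eq:mink} when $m(\ell)=0$. We also prove no regularity, so $L$ is not claimed to be a compactified divisor on a fixed open subset.

\section{Divisorial lattices and completions}\label{sec:lattices}

In Sections \ref{sec:lattices}--\ref{sec:mink}, the letters $M$, $N$, $b$ denote abstract objects, and $n=d+1\geq2$.

\subsection{Divisorial lattices}
Let $(M,\preceq)$ be a vector lattice over $\Q$, with $|x|=x\vee(-x)$. Suppose given a convex cone $N\subset M$, a symmetric multilinear map $(N-N)^n\to\R$ written as a product, an element $b\in N$ with $b^n>0$, and a function $\vol\colon M\to\R_{\geq0}$. We put $f=\vol^{1/n}$.

We call $x\in M$ \emph{effective} if $x\succeq0$, \emph{nef} if $x\in N$, \emph{big} if $\vol(x)>0$, and \emph{pseudo-effective} if $x+\varepsilon b$ is big for all $\varepsilon\in\Q_{>0}$. We write $x\leq y$ if $y-x$ is pseudo-effective.

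\begin{definition}\label{def:lattice}
These data form a \emph{divisorial lattice} if the following axioms hold.
\begin{itemize}[leftmargin=4em]
\item[(INT)] If $x\in N-N$ is nef or effective and $A_1,\dots,A_d\in N$, then $x\cdot A_1\cdots A_d\geq0$.
\item[(VOL)] The volume is homogeneous of degree $n$, increasing for $\preceq$ and continuous on finite dimensional subspaces, and $\vol(A)=A^n$ for $A\in N$.
\item[(BM)] If $x$ and $y$ are big, then $f(x+y)\geq f(x)+f(y)$.
\item[(FUJ)] If $\vol(x)>c>0$, then there is $P\in N$ with $P\preceq x$ and $P^n>c$.
\item[(MOD)] We have $\vol(x+|y|)+\vol(x-|y|)\geq\vol(x+y)+\vol(x-y)$ for all $x,y\in M$.
\item[(GEN)] There is a vector subspace $M_0\subset N$ such that the vector sublattice $M_1$ generated by $M_0$ lies in $N-N$ and has the following property. For $x\in M$ and $\varepsilon\in\Q_{>0}$, there are $x_1,x_2\in M_1$ with $x_1\preceq x\preceq x_2$ and $x_2-x_1\leq\varepsilon b$.
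\end{itemize}
\end{definition}

Axiom (INT) says that $(N-N,N)$ is an abstract divisorial space with an absolute $n$-intersection map in the sense of \cite[Section 2]{CG}. We fix a divisorial lattice until the end of Section \ref{sec:mink}.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item The pseudo-effective elements form a convex cone which contains all big, all nef and all effective elements.
\item The volume is increasing for $\leq$. In particular, it is invariant under translation by $M_0$.
\item An element $x$ is big if and only if $x\geq\varepsilon b$ for some $\varepsilon>0$. For every $x\in M$, there is $C$ with $-Cb\leq x\leq Cb$.
\item If $x\in N-N$ is pseudo-effective and $A_1,\dots,A_d\in N$, then $x\cdot A_1\cdots A_d\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sums of big elements are big by (BM). If $x$ is nef or effective, then $\vol(x+\varepsilon b)\geq\varepsilon^nb^n$ by (INT) and (VOL). This proves {\it(i)}.

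Let $x$ be big and $y\geq0$. For small $\varepsilon>0$, the element $x-\varepsilon b$ is big by continuity. Adding the big element $y+\varepsilon b$ gives $\vol(x+y)\geq\vol(x-\varepsilon b)$, and $\varepsilon\to0$ proves {\it(ii)}. The first claim in {\it(iii)} follows as well. The second holds because $b\pm x/C$ is big for large $C$.

For {\it(iv)}, choose $P\in N$ with $P\preceq x+\varepsilon b$. Apply (INT) to $P$ and to $x+\varepsilon b-P$, and let $\varepsilon\to0$.
\end{proof}

\subsection{The completion}

\begin{art}\label{completion}
The seminorm $\|x\|=\inf\{\varepsilon\in\Q_{>0}\mid-\varepsilon b\leq x\leq\varepsilon b\}$ defines the $b$-topology of \cite[\S2.2]{CG} for the preorder $\leq$. Up to equivalence, it does not depend on the choice of $b$. The Hausdorff completion $\hM$ is a real Banach space. Let $\hN$ be the closure of the image of $N$. We order $\hM$ by the closure of the pseudo-effective cone, which induces the given preorder on $M$. For $x\in\hM$ and $\varepsilon\geq0$, we have $\|x\|\leq\varepsilon$ if and only if $-\varepsilon b\leq x\leq\varepsilon b$.

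For $x\in N-N$ and $A_i\in N$, Lemma \ref{lem:order}{\it(iv)} gives
\[
|x\cdot A_1\cdots A_d|\leq b^n\,\|x\|\,\|A_1\|\cdots\|A_d\|.
\]
So the product is uniformly continuous on bounded subsets of $N^n$. By (GEN), the space $N-N$ is dense in $\hM$. Hence the product extends to a continuous map $\hM\times\hN^d\to\R$. This map is linear in the first variable and non-negative if the first variable is $\geq0$. On $\hN^n$, it is symmetric and increasing in each variable.
\end{art}

\section{Differentiability of the volume}\label{sec:diff}

We will use the following remark several times.

\begin{art}\label{principle}
Let $\varphi$ be concave on a neighborhood of $0$ in $\Q$ or in $\R$. If $\varphi(t)\geq\varphi(0)+at+o(t)$ for rational $t\to0$ of both signs, then $\varphi$ is differentiable at $0$ with derivative $a$. Indeed, the one-sided derivatives exist, and they satisfy $a\leq\varphi'_+(0)\leq\varphi'_-(0)\leq a$.
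\end{art}

\subsection{The lattice of differentiable directions}
The next result is the main step. It is stated for a sequence of base points, since we need uniformity along Fujita approximations.

\begin{proposition}\label{prop:key}
Let $(P_i)$ be a bounded sequence in $N$, and let $\mathcal U$ be a non-principal ultrafilter on $\N$ with $v=\lim_{\mathcal U}P_i^n>0$. For $x\in M$, put
\[
G(x)=\lim_{\mathcal U}\vol(P_i+x).
\]
Then for every $x\in M$, the function $t\mapsto G(tx)$ on $\Q$ is differentiable at $0$. If $x\in N-N$, then the derivative is $n\lim_{\mathcal U}P_i^d\cdot x$.
\end{proposition}

\begin{proof}
If $x\leq cb$ with $c\in\Q_{\geq0}$, then $\vol(P_i+x)\leq(P_i+cb)^n$. So $G$ is finite, and there is a constant $C$ with
\begin{equation}\label{eq:upper}
G(x)\leq v+C\|x\|\qquad\text{for }\|x\|<1.
\end{equation}
The function $G$ is increasing for $\leq$, invariant under $M_0$, and satisfies the inequality (MOD). By (BM), the set $\{G>0\}$ is convex and $g=G^{1/n}$ is concave on it.

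Let $W$ be the set of $x\in M$ such that $t\mapsto g(tx)$ is differentiable at $0$, and let $q(x)$ be the derivative. Clearly $W$ contains $M_0$ and is stable under multiplication by $\Q$.

\smallskip\noindent
Step 1: \emph{$W$ is a vector subspace and $q$ is linear.}

Let $x,y\in W$. For small $t$ of either sign, $g(2tx)$ and $g(2ty)$ are positive. Hence
\[
g(t(x+y))\geq\tfrac12\bigl(g(2tx)+g(2ty)\bigr)=g(0)+t\bigl(q(x)+q(y)\bigr)+o(t),
\]
and \ref{principle} applies.

\smallskip\noindent
Step 2: \emph{If $x\in W$, then $|x|\in W$.}

For $t>0$, the inequality (MOD) gives
\begin{equation}\label{eq:mod}
G(t|x|)+G(-t|x|)\geq G(tx)+G(-tx)=2v+o(t).
\end{equation}
By \eqref{eq:upper}, each term on the left is at most $v+O(t)$. So each is also at least $v-O(t)$. Thus $\varphi(t)=g(t|x|)$ is positive, and therefore concave, near $0$. Its one-sided derivatives satisfy $\varphi'_+(0)\leq\varphi'_-(0)$. The left side of \eqref{eq:mod} equals
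\[
2v+nv^{d/n}\bigl(\varphi'_+(0)-\varphi'_-(0)\bigr)t+o(t),
\]
which gives the opposite inequality.

\smallskip\noindent
Step 3: \emph{We have $W=M$.}

By Steps 1 and 2, $W$ is a vector sublattice, so it contains $M_1$. Let $x\in M$ and choose $x_1,x_2$ as in (GEN). Then $g(tx)$ lies between $g(tx_1)$ and $g(tx_2)$. It is therefore positive and concave near $0$, and both one-sided derivatives lie in $[q(x_1),q(x_2)]$. This interval has length $q(x_2-x_1)$, which is $O(\varepsilon)$ by \eqref{eq:upper}. Hence $x\in W$.

\smallskip
Finally, for $B\in N$ and $t\geq0$, we have $G(tB)=\lim_{\mathcal U}(P_i+tB)^n$. This computes the derivative on $N$, and by linearity on $N-N$.
\end{proof}

\begin{corollary}\label{cor:uniform}
For $C,v>0$, there is $t>0$ such that every $P\in N$ with $\|P\|\leq C$ and $P^n\geq v$ satisfies $P\geq tb$.
\end{corollary}

\begin{proof}
Otherwise there is a sequence of such elements with $P_i\not\geq b/i$. By Proposition \ref{prop:key}, we have $G(-tb)>0$ for some rational $t>0$. Then $P_i-tb$ is big for infinitely many $i$, which is a contradiction.
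\end{proof}

\subsection{The volume on the completion}
For $x\in\hM$, we define
\[
\vol(x)=\sup\{P^n\mid P\in N,\ P\leq x\},
\]
with $\sup\emptyset=0$. By (FUJ) and Lemma \ref{lem:order}{\it(ii)}, this extends the volume of $M$. We keep the notation $f$ and the word big. Again, $x$ is big if and only if $x\geq\varepsilon b$ for some $\varepsilon>0$, so the big cone is open and convex. A \emph{Fujita sequence} for a big $x$ is a sequence of elements $P_i\in N$ with $P_i\leq x$ and $P_i^n\to\vol(x)$. Such a sequence is bounded.

\begin{lemma}\label{lem:cont}
The volume is continuous on $\hM$. Hence $f$ is homogeneous and concave on the big cone of $\hM$, and $\vol(A)=A^n$ for $A\in\hN$.
\end{lemma}

\begin{proof}
If $x\geq\varepsilon b$ and $\|y-x\|\leq\eta\varepsilon$ with $\eta\in\Q\cap(0,1)$, then $(1-\eta)x\leq y\leq(1+\eta)x$. This gives continuity at big points. If $y_j\to x$ and $\vol(y_j)>v>0$ for all $j$, then Corollary \ref{cor:uniform} gives $t>0$ with $y_j\geq tb$ for all $j$, so $x$ is big. This gives continuity at the other points. The remaining claims follow by density.
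\end{proof}

\begin{theorem}\label{thm:diff}
Let $x\in\hM$ be big with Fujita sequence $(P_i)$. For every $y\in\hM$, the function $t\mapsto\vol(x+ty)$ is differentiable at $0$ with derivative $n\lim_iP_i^d\cdot y$.
\end{theorem}

\begin{proof}
Let first $y\in N-N$. In the notation of Proposition \ref{prop:key}, we have $f(x+ty)\geq G(ty)^{1/n}$ for rational $t$, with equality at $t=0$. By \ref{principle}, $\vol(x+ty)$ is differentiable at $0$ with derivative $n\lim_{\mathcal U}P_i^d\cdot y$. Since $\mathcal U$ is arbitrary, the ordinary limit exists.

A general $y$ lies between $y'-\varepsilon b$ and $y'+\varepsilon b$ with $y'\in N-N$ and $\varepsilon$ arbitrarily small. The claim for $y$ follows because the volume and the forms $P_i^d$ are increasing.
\end{proof}

\begin{corollary}\label{cor:siu}
Let $A,B\in\hN$.
\begin{enumerate}
\item If $A$ is big, then the derivative of $\vol$ at $A$ is $nA^d$, and $A^d\cdot y\geq(A^n)^{d/n}f(y)$ for all big $y\in\hM$.
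\item We have $\vol(A-B)\geq A^n-nA^d\cdot B$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:diff}, the derivative at $A$ is a continuous linear form. It agrees with $nA^d$ on $\hN$, since the volume is given there by the intersection product, and hence it agrees everywhere. The inequality in {\it(i)} says that the concave homogeneous function $f$ lies below its derivative at $A$.

The function $t\mapsto\vol(A-tB)$ is continuous and decreasing for $t\geq0$. Where it is positive, its derivative is $-n\lim_iP_i^d\cdot B$ with $P_i\leq A$, and this is at least $-nA^d\cdot B$. Integration gives {\it(ii)}.
\end{proof}

\section{The Minkowski problem for divisorial lattices}\label{sec:mink}

\subsection{Stability}
We show that near equality in (BM) forces two nef elements to be nearly proportional. The idea of following $\vol(A-tB)$ goes back to Diskant. It was used for divisors by Boucksom, Favre and Jonsson \cite{BFJ}, and over number fields by Ikoma \cite{Ik}. Their arguments use the mixed Hodge index inequalities, which are not among our axioms. The following lemma replaces them. The constants $C_j$ below depend only on $n$.

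\begin{lemma}\label{lem:mixed}
There is $s_0\in(0,1]$, depending only on $n$, with the following property. Let $P,B\in\hN$ with $P^n=B^n=1$, and put $\psi=P^d\cd\!B-1$. Then $\psi\geq0$ and
\[
(P+sB)^d\cdot B\geq(1+s)^d+\psi/2\qquad(0\leq s\leq s_0).
\]
\end{lemma}

\begin{proof}
By (BM) and Corollary \ref{cor:siu}{\it(i)}, we have $1+s\leq f(P+sB)\leq1+s+\psi s$ for $s\geq0$. In particular $\psi\geq0$.

Suppose that $\psi\leq1$. Then the polynomial $(P+sB)^n-(1+s)^n$ takes values in $[0,n3^d\psi]$ on $[0,1]$. All norms on the polynomials of degree $\leq n$ are equivalent, so there is $C_1\geq1$ with $|P^{n-k}\cdot B^k-1|\leq C_1\psi$ for all $k$. Choose $s_0$ with $C_1((1+s_0)^d-1)\leq1/2$. For $s\leq s_0$, we get
\[
(P+sB)^d\cdot B\geq1+\psi+\bigl((1+s)^d-1\bigr)(1-C_1\psi)\geq(1+s)^d+\psi/2.
\]
If $\psi>1$, then $(P+sB)^d\cdot B\geq1+\psi\geq3/2+\psi/2$, which also suffices.
\end{proof}

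\begin{theorem}\label{thm:stab}
For every $\varepsilon>0$, there is $\delta>0$, depending only on $\varepsilon$ and $n$, such that all $A,B\in\hN$ with $A^n=B^n=1$ and $A^d\cdot B\leq1+\delta$ satisfy $A\geq(1-\varepsilon)B$.
\end{theorem}

\begin{proof}
Put $\tau=s_0/4$. We claim that for sufficiently small $\delta>0$, there is $A'\in\hN$ with
\begin{equation}\label{eq:step}
(A')^n=1,\qquad (A')^d\cdot B\leq1+C_3\delta,\qquad A\geq\tau B+(1-\tau-C_3\delta)A'.
\end{equation}
Let $p(t)=f(A-tB)$ and $e(t)=1-t-p(t)$, so that $e(0)=0$. Consider $t\in[0,\tau]$ with $p(t)\geq1/2$. Take a Fujita sequence $(P_i)$ for $A-tB$, and put $p_i=f(P_i)$ and $\psi_i=(P_i/p_i)^d\cdot B-1$. Theorem \ref{thm:diff} gives $e'(t)=\lim_i\psi_i\geq0$.

We have $P_i+tB\leq A$, and $t/p_i\leq s_0$ for large $i$. So Lemma \ref{lem:mixed}, applied to $P_i/p_i$, yields
\[
1+\delta\geq A^d\cdot B\geq(P_i+tB)^d\cdot B\geq(p_i+t)^d+p_i^d\psi_i/2.
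\]
In the limit, $(p_i+t)^d$ becomes $(1-e(t))^d\geq1-d\,e(t)$. Hence
\[
0\leq e'(t)\leq2^n\bigl(\delta+d\,e(t)\bigr).
\]
As long as $t\leq\tau$ and $p(t)\geq1/2$, Gronwall's lemma gives $\delta+d\,e(t)\leq C_2\delta$ with $C_2=\exp(2^nd)$. If $\delta\leq1/(8C_2)$, this forces $p(t)\geq5/8$. Since $p$ is continuous, the estimates hold on all of $[0,\tau]$. Thus $e(\tau)\leq C_2\delta$ and $e'(\tau)\leq2^nC_2\delta$. Now \eqref{eq:step} holds with $C_3=2^{n+1}C_2$ and $A'=P_i/p_i$, where $t=\tau$ and $i$ is large.

Fix $k\in\N$. For $\delta$ small in terms of $k$ and $n$, we can apply \eqref{eq:step} successively $k$ times. With $\rho=1-\tau-C_3^k\delta>0$, we obtain
\[
A\geq\tau(1+\rho+\dots+\rho^{k-1})B.
\]
The coefficient tends to $1-(1-\tau)^k$ for $\delta\to0$. It remains to choose first $k$ large and then $\delta$ small.
\end{proof}

\begin{corollary}\label{cor:cauchy}
Let $A_i\in\hN$ with $A_i^n=1$ and $f(A_i+A_j)\to2$ for $i,j\to\infty$. Then $(A_i)$ converges in $\hN$.
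\end{corollary}

\begin{proof}
Write $f(A_i+A_j)=2+\eta$. The concave function $f((1-s)A_i+sA_j)$ equals $1$ at $s=0,1$ and $1+\eta/2$ at $s=1/2$. So its values on $[0,1]$ lie in $[1,1+\eta]$. Its $n$-th power is a polynomial in $s$, and equivalence of norms gives $A_i^{n-k}\cdot A_j^k=1+O(\eta)$ for all $k$.

By Theorem \ref{thm:stab}, for every $\varepsilon\in(0,1)$ we have $A_i\geq(1-\varepsilon)A_j$ for all large $i,j$. Hence the sequence is bounded, and $\|A_i-A_j\|\leq\varepsilon\sup_k\|A_k\|$ for large $i,j$.
\end{proof}

\begin{corollary}\label{cor:zariski}
Theorem \ref{thmC} holds for every divisorial lattice.
\end{corollary}

\begin{proof}
Continuity and {\it(i)} were shown in Lemma \ref{lem:cont} and Corollary \ref{cor:siu}. Let $x$ be big, and let $P_i\in\hN$ be any sequence with $P_i\leq x$ and $P_i^n\to\vol(x)$. For $A_i=P_i/f(P_i)$, we have
\[
2\leq f(A_i+A_j)\leq f(x)/f(P_i)+f(x)/f(P_j)\longrightarrow2.
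\]
So every such sequence converges, which proves existence and uniqueness in {\it(ii)}. Theorem \ref{thm:diff} gives the formula for the derivative. Taking $y=x$ and using homogeneity, we get $P^d\cdot x=P^n$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{thm:mink}
Theorem \ref{thmA} holds for every divisorial lattice.
\end{theorem}

\begin{proof}
A polarization satisfies $L\geq\varepsilon b$ for some $\varepsilon>0$, so {\it(i)} implies {\it(ii)}. Corollary \ref{cor:siu}{\it(i)} for the element $b$ shows that {\it(ii)} implies {\it(iii)}.

Assume $m=m(\ell)>0$. Since $\ell$ is non-negative on effective elements, (FUJ) gives $\ell(x)\geq mf(x)$ for all big $x\in M$. Hence $\ell$ is non-negative on pseudo-effective elements, and $|\ell(x)|\leq\ell(b)\|x\|$. So $\ell$ extends continuously to $\hM$, and $\ell\geq mf$ on the big cone of $\hM$.

Call a sequence $A_i\in\hN$ \emph{minimizing} if $A_i^n=1$ and $\ell(A_i)\to m$. For such a sequence, we have
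\[
2\leq f(A_i+A_j)\leq\bigl(\ell(A_i)+\ell(A_j)\bigr)/m\longrightarrow2.
\]
By Corollary \ref{cor:cauchy}, all minimizing sequences converge. Interlacing two of them shows that they have a common limit $A$. The function $\ell-mf$ is non-negative on the open big cone and vanishes at $A$. So its derivative at $A$ is zero, which means $\ell=mA^d$. Thus $L=m^{1/d}A$ solves the equation, and $L^n=m^{n/d}$.

If $\ell=(L')^d$ for a polarization $L'$, then Corollary \ref{cor:siu}{\it(i)} shows that $m=f(L')^d$ and that $L'/f(L')$ is a minimizer. Hence $L'=L$.

It remains to prove continuity. For $B\in\hN$, Corollary \ref{cor:siu}{\it(ii)} shows that $L-tB$ is big whenever $t\geq0$ and $nt\,\ell(B)<L^n$. Hence $\|B\|\leq n\|L\|\ell(B)/L^n$. Suppose that $\ell_j=L_j^d$ tends to $\ell$ uniformly on bounded subsets of $N$. Then $(1-\eta_j)\ell\leq\ell_j\leq(1+\eta_j)\ell$ on $\hN$ with $\eta_j\to0$. So $m(\ell_j)\to m$, and $L_j/f(L_j)$ is a minimizing sequence for $\ell$. This gives $L_j\to L$.
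\end{proof}

\begin{corollary}\label{cor:dual}
\begin{enumerate}
\item A linear form $\ell$ on $M$ is a pointwise limit of forms $A^d$ with $A\in N$ if and only if it is non-negative on effective elements and on nef elements.
\item An element $x\in\hM$ satisfies $x\geq0$ if and only if $A^d\cdot x\geq0$ for all $A\in N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both conditions are necessary. If $\ell$ satisfies the condition in {\it(i)}, then $\ell+\varepsilon b^d=L_\varepsilon^d$ for a polarization $L_\varepsilon$, and we approximate $L_\varepsilon$ by elements of $N$. If $x\not\geq0$, then the Hahn--Banach theorem gives a continuous linear form which is non-negative on $\hM_{\geq0}$ and negative at $x$. The same approximation gives $A\in N$ with $A^d\cdot x<0$.
\end{proof}

\section{Global theory over an adelic curve}\label{sec:global}

We return to the setting of \S\ref{subsec:notation}. For $x=(D,g)\in M$, we write $x\succeq0$ if $D$ is effective and $g_\omega\geq0$ for all $\omega\in\Omega$. For $a\in F^\times$, we put $\hdiv(a)=(\operatorname{div}a,-\log|a|)$. An integrable function $\lambda$ on $\Omega$ gives an element $(0,\lambda)\in M$. It is nef if $\int\lambda\,d\nu\geq0$, by \cite[Remark 6.25, Proposition 6.31]{CG}. Let $M_0\subset N$ be the vector space spanned by all $\hdiv(a)$ and all $(0,\lambda)$ with $\int\lambda\,d\nu=0$.

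\subsection{Arithmetic volumes}

\begin{art}\label{facts}
Let $x=(D,g)$ with $D$ a Cartier divisor on a model $X$. The space
\[
H^0(x)=\{a\in F^\times\mid D+\operatorname{div}a\geq0\}\cup\{0\}
\]
with the norms $\|a\|_\omega=\sup|a|_\omega e^{-g_\omega}$ is an adelic vector bundle on $S$. It does not depend on the choice of $X$. For an adelic vector bundle $V$, let $\hdeg_+(V)$ be the supremum of the Arakelov degrees of its subspaces. The \emph{arithmetic volume} is
\[
\vol(x)=\lim_{k\to\infty}\frac{n!}{k^n}\,\hdeg_+H^0(kx).
\]
We use the following known results.
\begin{enumerate}[label={\it(\alph*)}]
\item If $V$ has dimension $r$ and $V'\subset V$ is a subspace, then $\hdeg V=\hdeg V'+\hdeg(V/V')+O(r\log r)$ for the induced and the quotient norms. The implied constant depends only on $S$ \cite[\S4.3]{CM1}.
\item The limit above exists. The volume is homogeneous of degree $n$, so it extends to $\Q$-divisors. It is continuous on finite dimensional subspaces and satisfies (BM) \cite[\S6.4]{CM1}. The hypothesis on minimal slopes of tensor products made there holds in characteristic zero by \cite[Chapter 5]{CM1}, and for all perfect fields by \cite{CM3}.
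\item If $A$ is $S$-ample, then $\vol(A)=A^n$. This is the Hilbert--Samuel formula of \cite{CM3}, together with the positivity of the asymptotic minimal slope of $A$ \cite[Remark 6.30]{CG}.
\item If $\vol(x)>c>0$, then on some birational modification $x=P+E$, where $P$ is $S$-ample with $\vol(P)>c$, and where for some $k\geq1$ there is a non-zero $a\in H^0(kE)$ with $\int\log\|a\|_\omega\,\nu(d\omega)\leq0$. This is Liu's Fujita approximation \cite{Liu}.
\end{enumerate}
\end{art}

\subsection{The lattice of metrized divisors}

\begin{lemma}\label{lem:lattice}
$(M,\preceq)$ is a vector lattice. The Green function of $x\vee y$ is the maximum of the Green functions of $x$ and $y$.
\end{lemma}

\begin{proof}
It suffices to construct $x\vee0$ for $x=(D,g)$ with $D$ Cartier. We pass to a model on which the fractional ideal $\OO_X+\OO_X(-D)$ is invertible. Then $D=D_+-D_-$ with effective Cartier divisors of disjoint support. Write $x=(D_+,g_+)-(D_-,g_-)$ in $M$. Then $\max(g,0)=g_+-u$ with $u=\min(g_+,g_-)$. As the supports are disjoint, $u$ is a continuous function on each $X_\omega^\an$. It is $S$-measurable, since this is tested at individual points.

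To see that $u$ is $S$-bounded, choose a Cartier divisor $H$ such that $H-D_+$ and $H-D_-$ are generated by global sections $s_i^+$ and $s_j^-$. The products $s_i^+1_{D_+}$ and $s_j^-1_{D_-}$ generate $\OO_X(H)$. For a finite generating family of sections and an $S$-bounded metric, the logarithm of the maximum of the norms is $S$-bounded \cite[Remark 6.11, Example 6.12]{CG}. Applying this to the three families gives the claim.

Hence $(D_+,\max(g,0))\in M$. It is the least upper bound of $x$ and $0$ because all models are normal.
\end{proof}

\begin{proposition}\label{prop:mod}
For $x,y\in M$, we have $\vol(x\vee y)+\vol(x\wedge y)\geq\vol(x)+\vol(y)$.
\end{proposition}

\begin{proof}
The argument is a metrized form of the base point free pencil trick. Let $k$ be sufficiently divisible, and let $V_1\subset H^0(kx)$ and $V_2\subset H^0(ky)$ be subspaces. We give $V=V_1\oplus V_2$ the maximum norms. Its dimension is $O(k^d)$. Consider the map
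\[
\delta\colon V\longrightarrow H^0(k(x\vee y)),\qquad(a_1,a_2)\longmapsto a_1-a_2.
\]
Its kernel consists of the pairs $(a,a)$ with $a\in V_1\cap V_2$. Such an $a$ lies in $H^0(k(x\wedge y))$. Its norm there is the maximum of its norms in $V_1$ and $V_2$, since $e^{-\min(g,g')}=\max(e^{-g},e^{-g'})$. Therefore
\[
\hdeg(\ker\delta)\leq\hdeg_+H^0(k(x\wedge y)).
\]
The map $\delta$ has norm $\leq1$ at non-archimedean places. It has norm $\leq2$ at the archimedean places, which form a set of finite measure. Therefore
\[
\hdeg(V/\ker\delta)\leq\hdeg_+H^0(k(x\vee y))+O(k^d).
\]
We apply \ref{facts}{\it(a)} to the subspaces $V_1$ and $\ker\delta$ of $V$ and obtain
\[
\hdeg V_1+\hdeg V_2\leq\hdeg_+H^0(k(x\wedge y))+\hdeg_+H^0(k(x\vee y))+O(k^d\log k).
\]
Now take the supremum over $V_1$ and $V_2$, divide by $k^n/n!$ and let $k\to\infty$.
\end{proof}

For a tuple $a=(a_0,\dots,a_r)\neq0$ of elements of $F$, we put $\oD_a=\bigvee_{a_i\neq0}(-\hdiv(a_i))$. Its Green function is $\log\max_i|a_i|$. Let $M_1$ be the vector sublattice generated by $M_0$. As in any vector lattice, it consists of the differences of finite suprema of elements of $M_0$.

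\begin{lemma}\label{lem:gen}
The lattice $M_1$ contains all $(0,\lambda)$ and is contained in $N-N$. For $x\in M$ and $\eta>0$, there are $x'\in M_1$ and an integrable function $\lambda\geq0$ with
\[
|x-x'|\preceq(0,\lambda),\qquad\int_\Omega\lambda\,d\nu<\eta.
\]
\end{lemma}

\begin{proof}
By assumption, there is $a\in K^\times$ such that $\lambda_0=\bigl|\log|a|\bigr|$ has positive integral. For every $r\in\R$, the function $r\log|a|$ has integral zero, so $(0,r\lambda_0)\in M_1$. Any $(0,\lambda)$ differs from one of these by an element of $M_0$. This proves the first claim.

Up to a positive rational factor, a finite supremum of elements of $M_0$ has a Green function $\max_i(\log|a_i|+\lambda_i)$. It is semipositive, and the underlying divisor is base point free on a suitable model. By \cite[Remark 6.38]{CG}, it becomes nef after adding some $(0,\lambda)$ with $\lambda\geq0$. Hence $M_1\subset N-N$.

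For the last claim, let $x$ live on a model $X\subset\PP^l_K$. A multiple of its underlying divisor is a difference of very ample divisors. After subtracting a rational multiple of some $\oD_a-\oD_{a'}$, we may assume $x=(0,u)$. Then $u_\omega$ is continuous on $X_\omega^\an$, and $|u_\omega|\leq c(\omega)$ for an integrable function $c$.

For a form $s$ of degree $k$ over $K$ in the coordinates $z_j$, put $\|s\|=|s|/\max_j|z_j|^k$. Consider the countable set of families of functions
\[
\varphi=\frac1k\max_i\bigl(\log\|s_i\|+r_i\bigr),
\]
where $r_i\in\Q$ and the $s_i$ are forms of degree $k$ without common zero on $X$. Let $w_1,w_2,\dots$ enumerate its $\Q$-span. For each $\omega$, the functions $w_{j,\omega}$ form a vector lattice containing the rational constants. They separate the points of $X_\omega^\an$, because $K$ is dense in $K_\omega$. So they are dense in $C(X_\omega^\an)$ by the Stone--Weierstrass theorem.

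If $E\in\mathcal A$ has finite measure, then $(0,1_E\varphi)\in M_1$. Indeed, replacing $r_i$ by $r_i1_E$ gives $(0,\varphi_E)\in M_1$, with $|\varphi_E|\leq c'$ for some integrable $c'$, and
\[
1_E\varphi=\max\bigl(-1_Ec',\min(\varphi_E,1_Ec')\bigr).
\]
The set $\{c>0\}$ is $\sigma$-finite. On it, the functions $\omega\mapsto\sup|u_\omega-w_{j,\omega}|$ are measurable by \cite[Corollary 6.2.14]{CM1}. For $\theta>0$, let $E_j\subset\{c>0\}$ be the set where $j$ is the first index with $\sup|u_\omega-w_{j,\omega}|\leq\theta c(\omega)$. These sets form a measurable partition of $\{c>0\}$.

Choose finitely many subsets $E'_j\subset E_j$ of finite measure such that the complement $E'$ of their union satisfies $\int_{E'}c\,d\nu<\theta$. Then $x'=(0,\sum_j1_{E'_j}w_j)$ and $\lambda=\theta c+1_{E'}c$ have the required properties for small $\theta$.
\end{proof}

\begin{theorem}\label{thm:global}
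With the arithmetic intersection numbers and the arithmetic volume, $(M,N,b)$ is a divisorial lattice. In particular, Theorems \ref{thmA} and \ref{thmC} hold.
\end{theorem}

\begin{proof}
Axiom (INT) is \cite[Theorem 6.39]{CG}. The volume is increasing for $\preceq$ by its definition. If $A$ is nef and $H$ is $S$-ample on the same model, then $A+\varepsilon H$ is $S$-ample \cite[Proposition 6.31]{CG}. So \ref{facts}{\it(b)} and {\it(c)} give (VOL) and (BM).

In the situation of \ref{facts}{\it(d)}, put $\lambda(\omega)=-\frac1k\log\|a\|_\omega$. Then $P'=P-\frac1k\hdiv(a)+(0,\lambda)$ is nef, and it satisfies $P'\preceq x$ and $(P')^n\geq P^n>c$. This is (FUJ). Axiom (MOD) is Proposition \ref{prop:mod} for $x+y$ and $x-y$.

For (GEN), take $x_1=x'-(0,\lambda)$ and $x_2=x'+(0,\lambda)$ with $x'$ and $\lambda$ as in Lemma \ref{lem:gen}. Modulo $M_0$, the difference $x_2-x_1$ is $(0,r\lambda_0)$ with $r=O(\eta)$. By Lemma \ref{lem:order}, whose proof does not use (GEN), it is $\leq\varepsilon b$ for small $\eta$.
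\end{proof}

\begin{remark}\label{rem:compactified}
Let $U$ be a variety with function field $F$. A strongly arithmetically nef compactified $S$-metrized divisor of $U$ is given by a sequence in $N$ which is Cauchy with respect to some weak boundary divisor $\overline B$ \cite[Section 7]{CG}. Since $\overline B\leq Cb$ for some $C$, the sequence converges in $\hN$. By continuity, the resulting map to $\hN$ preserves the intersection numbers of \cite[Theorem A]{CG}. So Theorem \ref{thmC} and the uniqueness in Theorem \ref{thmA} apply to the classes of these divisors.
\end{remark}

Over a number field, a linear form which is non-negative on effective divisors and zero on $M_0$ is also non-negative on $N$, as the argument in \ref{small} shows. Over a general adelic curve this fails. So the product formula cannot replace the condition on nef elements in Corollary \ref{cor:dual}{\it(i)}.

\begin{example}
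Let $K$ be the function field of $\PP^2_\Q$, and let $\Omega$ be the set of prime divisors weighted by their degrees. Let $Y\subset\PP^2\times\check\PP^2$ be the flag variety with hyperplane classes $h_1,h_2$, and let $X$ be the generic fiber of the first projection $\pi$. We give each prime divisor $Z$ of $Y$ the weight $Z\cdot h_2^2$. This is a proper adelic curve with field $F=\Q(Y)$ which restricts to $S$ on $K$.

Evaluating metrized divisors at these places gives a form $\ell$ on $M$. It is non-negative on effective divisors and zero on $M_0$, and $\ell(\mathcal D)=\mathcal D\cdot h_2^2$ for divisors $\mathcal D$ on $Y$.

Take $\mathcal D$ of class $3h_2-h_1$. Then $\pi_*\OO_Y(k\mathcal D)=\operatorname{Sym}^{3k}(T_{\PP^2}(-1))(-k)$ is semistable of slope $k/2$. So $\mathcal D$ is $S$-ample by \cite[Remark 6.30]{CG}, while $\ell(\mathcal D)=-1$. Hence $\ell$ is not even a limit of forms $A^d$.
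\end{example}

\section{Comparing with Moriwaki's heights}\label{sec:moriwaki}

In this section, $K$ is a number field with its standard adelic curve, and we prove Theorem \ref{thmB}. Let $\Lambda\subset M$ be the vector sublattice generated by the principal divisors. It consists of the rational multiples of the differences $\oD_x-\oD_y$. The divisors $\oD_x$ are nef, being pull-backs of $\OO(1)$ with its canonical metric. Every element of $\Lambda$ comes from a classical arithmetic $\Q$-divisor with continuous Green function on a projective $\OO_K$-model.

\begin{lemma}\label{lem:dense}
The image of $\Lambda$ is dense in $\hM$.
\end{lemma}

\begin{proof}
We first show that for every place $v$, the lattice $\Lambda$ contains a positive multiple of $(0,1_{\{v\}})$. If $v$ is archimedean, take $\max(0,\log|a|)$ for some $a\in\OO_K$ which has absolute value $>1$ only at $v$. If $v$ lies over a prime $p$, take $\max(0,\min(-\log|a|,-\log|p|))$, where $a$ generates a positive power of the prime ideal of $v$.

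So every integrable $\lambda$ is an $L^1$-limit of functions $\lambda'$ with $(0,\lambda')\in\Lambda$. The maximum of Green functions is $1$-Lipschitz at each place. Hence the last claim of Lemma \ref{lem:gen} holds with $x'\in\Lambda$. Finally, $\|(0,\lambda)\|=O(\int\lambda\,d\nu)$ for $\lambda\geq0$, as in the proof of Theorem \ref{thm:global}.
\end{proof}

\begin{art}\label{small}
For $z\in\Lambda$, let $\Gamma(z)=\{a\in F^\times\mid z+\hdiv(a)\succeq0\}$ be the set of non-zero small sections. Over a number field, the volume can be computed by counting small sections \cite{Ch1}. For big $z$ and sufficiently divisible $k$, this gives
\begin{equation}\label{eq:count}
\log\#\Gamma(kz)=[K:\Q]\vol(z)\,k^n/n!+o(k^n).
\end{equation}

Let $h$ be the height of a proper adelic curve with field $F$. If $\oD_y\preceq\oD_x$, then $\max_j|y_j|\leq\max_i|x_i|$ for every absolute value of $F$. Indeed, an absolute value which is non-trivial on $K$ is a power of one given by a point of some $X_v^\an$, and we use the inequality of Green functions. One which is trivial on $K$ has a center on the model $X$, and we use the inequality of Cartier divisors there.

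Both $\oD_x$ and $h(x)$ are additive under Segre products. Hence there is a unique linear form $\ell$ on $\Lambda$ with $\ell(\oD_x)=h(x)$, and it is non-negative on effective elements. It vanishes on principal divisors by the product formula.

By \eqref{eq:count}, a multiple of a big $z\in\Lambda$ is effective up to a principal divisor, so $\ell(z)\geq0$. By Lemma \ref{lem:dense}, $\Lambda$ contains a big element. It follows that $\ell$ is increasing for $\leq$ and continuous for $\|\cdot\|$. So $\ell$ extends uniquely to a continuous linear form on $\hM$, and the extension is non-negative on $\hM_{\geq0}$.
\end{art}

\begin{proof}[Proof of Theorem \ref{thmB}]
Since the $\oD_x$ are nef, {\it(i)} implies {\it(ii)} by Theorem \ref{thmA}.

Assume {\it(ii)}. Any two big elements of $N$ dominate positive multiples of each other, so they give comparable heights. We may therefore replace $b$ by
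\[
H=\oD_{(1,t_1)}+\dots+\oD_{(1,t_d)}+\oD_{(1,2)}
\]
for a transcendence basis $t=(t_1,\dots,t_d)$ of $F$. We count as in Moriwaki's proof of the Northcott property \cite{Mo}. For coprime polynomials $p_0,\dots,p_e\in\Z[t]$, the height $H^d\cdot\oD_p$ is a fixed positive multiple of
\[
\int_{|t_1|=\dots=|t_d|=1}\log\max_j|p_j|+\log2\cdot\sum_{i=1}^d\max_j\deg_{t_i}p_j,
\]
where we integrate against the Haar probability measure. Both terms are non-negative. By the projection formula, the height on $F$ is the canonical extension of this height on $\Q(t)$.

Let $a\in F$ with $h(1:a)\leq R$, where $R\geq1$. The characteristic polynomial of $a$ over $\Q(t)$ has degree $e=[F:\Q(t)]$, and its coefficient vector $p$ has $H$-height $O(R)$. So the $p_j$ have degree $O(R)$ and logarithmic Mahler measure $O(R)$. Their coefficients are then bounded by $\exp(O(R))$. This leaves $\exp(O(R^{d+1}))$ possibilities for $a$, which proves {\it(iii)}.

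Assume {\it(iii)}, with the bound $CR^n$ for $R\geq1$. Let $\ell$ be the form of \ref{small} and let $z\in\Lambda$ be big. For $a_0,a\in\Gamma(kz)$, we have $\oD_{(a_0,a)}\preceq kz$, and hence $h(a_0:a)\leq k\ell(z)$. Fixing $a_0$, we obtain
\[
\log\#\Gamma(kz)\leq C\max(1,k\ell(z))^n.
\]
By \eqref{eq:count}, this gives $\vol(z)\leq C\,n!\,\ell(z)^n$. By density and continuity, the inequality holds for all big $z\in\hM$. Thus $m(\ell)>0$, and Theorem \ref{thmA} gives {\it(i)}.

By Lemma \ref{lem:dense}, the height determines $L^d$, and so it determines $L$. Conversely, for any polarization $L$, the form $L^d$ is non-negative on effective divisors and zero on principal divisors. Such a form makes $F$ a globally valued field. As $F$ is countable, its height comes from a proper adelic curve \cite{BDHS}. This proves the last claim.
\end{proof}

\begin{example}
In the running example of \S\ref{subsec:example}, we have $d=1$ and $\ell(x)=\oD\cdot x$. If $\vartheta\neq0$, then $\oD$ is a polarization and $m(\ell)^2=2\int_0^1\vartheta$. If $\vartheta=0$, then testing with $\oD+\varepsilon b$ gives $m(\ell)=0$. So the height satisfies Theorem \ref{thmB}{\it(iii)} exactly when the convex body under the graph of $\vartheta$ has positive area. In that case, $\oD$ is the only polarization with this height, toric or not.
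\end{example}

\end{document}
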